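# Uniformization of projective special Kähler manifolds, and compact examples that are not locally symmetric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Lorentzian affine hypersphere over a complete, simply connected projective special Kähler manifold is properly embedded. The base is diffeomorphic to Euclidean space, and every complete projective special Kähler manifold has discrete and faithful monodromy. We then construct infinitely many commensurability classes of compact projective special Kähler surfaces that are not locally symmetric. As an application, we obtain a compact negatively curved Kähler surface, not homotopy equivalent to a locally symmetric space, whose fundamental group is a Zariski dense Anosov subgroup of $\mathrm{Sp}(6,\mathbb R)$.

## 1. Introduction

Let $(V_{\mathbb R},Q)$ be a real symplectic vector space of dimension $2n+2$. Let $V$ be its complexification and put $h(u,v)=iQ(u,\bar v)$. Let $M$ be a connected complex $n$-manifold with universal cover $N$ and fundamental group $\Gamma$.

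A *projective special Kähler (PSK) structure* on $M$ consists of a *monodromy* $\rho:\Gamma\to\mathrm{Sp}(V_{\mathbb R})$ and an equivariant holomorphic immersion $N\to\mathbb P(V)$, $x\mapsto H^{3,0}_x$, called the *period map*. They satisfy two conditions:

* the cone $\hat N=\bigsqcup_x (H^{3,0}_x\setminus 0)\to V$ is Lagrangian;
* $h$ is positive on $H^{3,0}_x$ and negative definite on its orthogonal complement $H^{2,1}_x$ in the tangent space of the cone.

This is the geometry of Calabi–Yau threefold moduli and of $N=2$ supergravity [St, Fr]. It determines a Kähler metric on $M$, recalled in §2. Baues and Cortés [BC] showed that the real part map immerses
$$S=\{\Omega\in\hat N: h(\Omega,\Omega)=1\}$$
in $V_{\mathbb R}$ as a Lorentzian proper affine hypersphere.

### What was known

In definite signature, completeness is understood. Complete affine special Kähler manifolds are flat [Lu], and the projective analogue gives $\mathbb{CP}^n$ [BC]. Complete hyperbolic affine spheres are properly embedded, by work of Cheng–Yau and A.-M. Li (see [CY]).

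In the Lorentzian signature considered here, the homogeneous examples with semisimple group are classified [AC], and there are many complete noncompact examples [CDS]. For $n=1$, compact PSK curves give maximal representations into $\mathrm{Sp}(4,\mathbb R)$, which are discrete and faithful [BIW]; see also [CTT]. Filip [Fi] proved uniformization and Anosov theorems for another class of weight three variations over curves.

For $n\ge2$ I know of no general embedding or discreteness theorem. The only compact examples I know of are locally symmetric, such as those in [BC, §5]. Contractibility of marked moduli spaces is conjectured in physics [RV]. The preprint [LS] asserts a global Torelli theorem for Hodge-metric completions of Calabi–Yau moduli spaces; it is not used here.

### New results

**Theorem A.** *Let $M$ be a complete PSK manifold of dimension $n$, and let $o\in N$.*

1. *$N$ is diffeomorphic to $\mathbb R^{2n}$.*
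2. *The period map is a closed embedding into $\{h>0\}\subset\mathbb P(V)$. Its image is bounded in an affine chart $\mathbb C^{2n+1}$, and $N$ is Stein.*
3. *In the Hodge norm at $o$, $\|\rho(\gamma)\|\ge\cosh d(o,\gamma o)$. In particular $\rho$ is discrete and faithful.*
4. *The real part map embeds $\hat N$ as an open cone in $V_{\mathbb R}$, and embeds the affine hypersphere $S$ properly.*

No integral structure or geometric origin is assumed.

**Theorem B.** *Let $\ell\ge12$ be divisible by $4$. Let $M_\ell$ be the minimal smooth projective model of the surface*
$$a^\ell=1+(u^2+v^2)^2,\qquad b^\ell=1+(u^2-v^2)^2$$
*in $\mathbb C^4$. Then $M_\ell$ has a PSK structure whose monodromy is Zariski dense in $\mathrm{Sp}(6,\mathbb R)$. Its Chern numbers are*
$$c_1^2=24(\ell-2)^2,\qquad c_2=9\ell^2-48\ell+96 .$$
*No finite cover of $M_\ell$ is homotopy equivalent to a closed locally symmetric manifold, or to a finite cover of $M_{\ell'}$ with $\ell'\ne\ell$. The affine hypersphere $S\subset\mathbb R^6$ has a discrete group of affine automorphisms, acting cocompactly.*

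Let $P_2\subset \mathrm{Sp}(V_{\mathbb R})$ be the stabilizer of an isotropic plane.

**Theorem C.** *If a compact PSK manifold has word hyperbolic fundamental group and Zariski dense monodromy, then the monodromy is $P_2$-Anosov.*

**Corollary D.** *Every $M_\ell$ is aspherical, and $\pi_1(M_\ell)$ is a discrete Zariski dense subgroup of $\mathrm{Sp}(6,\mathbb R)$. It is word hyperbolic and $P_2$-Anosov if $\ell=12$ or $8\mid\ell$. A finite cover of $M_{12}$ carries a Kähler metric of negative sectional curvature.*

Negatively curved compact Kähler manifolds that are not homotopy equivalent to locally symmetric spaces go back to Mostow and Siu [MS]; see also [Z, ST]. To my knowledge, none was previously known to have a linear fundamental group. I do not know whether Theorem B has an analogue for $n\ge3$.

The proofs of Theorems A and C are inspired by the theory of spacelike submanifolds of pseudo-hyperbolic space [CTT, BK, MST]. Theorem B uses Simpson's method of uniformization [Si]. Its cubic form was suggested by the Heckman–Opdam hypergeometric system of type $A_2$, although that system is not used.

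## 2. Basic estimates

In §§2–3, $N$ is complete.

Put $H^{1,2}=\overline{H^{2,1}}$ and $H^{0,3}=\overline{H^{3,0}}$. The decomposition
$$V=H_x^{3,0}\oplus H_x^{2,1}\oplus H_x^{1,2}\oplus H_x^{0,3}$$
is $h$-orthogonal, with signs $+,-,+,-$. Reversing the negative signs gives the *Hodge norm* $\|\cdot\|_x$.

Let $\Omega$ be a local smooth section of $H^{3,0}$ with $h(\Omega,\Omega)=1$. For a real tangent vector $X$,
$$d\Omega(X)=i\alpha(X)\Omega+\theta X,$$
where $\alpha$ is real and $\theta:T_xN\to H_x^{2,1}$ is an isomorphism. The metric is $|X|=\|\theta X\|$. It has Kähler potential $-\log h(\Omega',\Omega')$ for any nonvanishing holomorphic section $\Omega'$, and it is the negative of the metric in [BC].

By Strominger's formula [St, Fr], the bisectional curvature is that of the ball of holomorphic curvature $-4$ plus a nonnegative term. The Schwarz lemma of [Ni, Theorem 1.4] applies to a complete Kähler manifold whose bisectional curvature is bounded below and whose holomorphic sectional curvature is at least $-4$. It gives:

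**(S)** *Every holomorphic map from $N$ to the unit disc, with metric $|dz|/(1-|z|^2)$, is $1$-Lipschitz.*

### A gradient inequality

Let $\mathcal A$ be the space of real endomorphisms $A$ with $Q(Au,v)=Q(u,Av)$. These are self-adjoint for $h$. Put $\langle A,A'\rangle=\frac12\operatorname{tr}(AA')$, a nondegenerate form. Identify $\Lambda^2V_{\mathbb R}$ with $\mathcal A$ by
$$(e\wedge f)v=Q(v,f)e-Q(v,e)f.$$
For $\zeta=e+if$ put
$$A_\zeta=2\,e\wedge f,\qquad\text{so that}\qquad A_\zeta v=h(v,\zeta)\zeta-h(v,\bar\zeta)\bar\zeta .$$
Every element of rank two has this form. We have $A_\zeta^2=h(\zeta,\zeta)A_\zeta$ and
$$\langle A_\zeta,A_{\zeta'}\rangle=|h(\zeta,\zeta')|^2-|h(\zeta,\bar\zeta')|^2. \tag{1}$$

The projection onto $H^{3,0}_x\oplus H^{0,3}_x$ is $P_x=A_{\Omega_x}$. For $A\in\mathcal A$ define
$$\phi_A(x)=\langle A,P_x\rangle=h(A\Omega_x,\Omega_x).$$
Since $Q(A\Omega,\Omega)=0$, we can write
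$$A\Omega=\phi_A\Omega+b_A+c_A,\qquad b_A\in H^{2,1},\quad c_A\in H^{1,2}.$$
In particular $P_xAP_x=\phi_A(x)P_x$. Differentiating $\phi_A$ gives $d\phi_A(X)=2\operatorname{Re}h(b_A,\theta X)$. Also $\phi_{A^2}=h(A\Omega,A\Omega)$. Therefore
$$\theta(\nabla\phi_A)=-2b_A,\qquad \phi_{A^2}=\phi_A^2-\|b_A\|^2+\|c_A\|^2, \tag{2}$$
and so
$$|\nabla\phi_A|^2\ge4(\phi_A^2-\phi_{A^2}). \tag{3}$$

Define the symmetric function $\beta(x,y)=\langle P_x,P_y\rangle$.

**Proposition 1.** *Fix $o\in N$ and write $\beta=\beta(o,\cdot)$. Then*
$$\beta(x)\ge\cosh^2 d(o,x).$$
*The function $r=\operatorname{arccosh}\sqrt\beta$ satisfies $|\nabla r|\ge1$ away from $o$. Every downward gradient line of $\beta$ converges to $o$, and $N$ is diffeomorphic to $\mathbb R^{2n}$.*

*Proof.* Decompose $\Omega_x=a\Omega_o+b+c+a'\bar\Omega_o$ at $o$. Then
$$\beta(x)=|a|^2-|a'|^2=1+\|b\|^2-\|c\|^2 .$$
For small $d=d(o,x)$ we have $\|b\|=d+O(d^2)$ and $\|c\|=O(d^2)$. So $o$ is a nondegenerate local minimum of $\beta$, with value $1$.

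Since $P_o^2=P_o$, inequality (3) gives $|\nabla\beta|^2\ge4\beta(\beta-1)$. Thus $|\nabla r|\ge1$ wherever $\beta>1$.

The vector field $-\nabla\beta/\sqrt{1+|\nabla\beta|^2}$ is complete and has a hyperbolic sink at $o$. Its basin $U$ is open and diffeomorphic to $\mathbb R^{2n}$. On $U\setminus\{o\}$ we have $\beta>1$, so the orbit from $x\in U$ to $o$ has length at most $r(x)$. Hence $\beta\ge\cosh^2d(o,\cdot)$ on $U$, and by continuity on $\overline U$.

The boundary $\partial U$ is invariant under the flow and has positive distance from $o$. So $\beta-1$, and hence $|\nabla\beta|$, is bounded below by a positive constant on $\partial U$. Along a forward orbit in $\partial U$ we would then have $\beta\to-\infty$, which is impossible. Thus $\partial U$ is empty and $U=N$. ∎

**Lemma 2.** *Let $A\in\mathcal A$ have rank two and satisfy $A^2=tA$ with $t\ge0$. Suppose that $\phi=\phi_A$ is nonnegative and not identically zero. Then $\phi>0$. At each point $x$ we have $A=\phi(x)A_\zeta$, where $\zeta=\Omega+b+c$ with $b\in H^{2,1}$, $c\in H^{1,2}$, and*
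$$\|c\|\le1,\qquad \|b\|^2=1-\frac t\phi+\|c\|^2\le2,\qquad \theta(\nabla\log\phi)=-2b .$$
*In particular $\log\phi$ is $3$-Lipschitz, $\|\zeta\|_x\le2$, and $\phi(x)\le\|A\|_x\le8\phi(x)$.*

*Proof.* Write $A=A_{\zeta_0}$ and put $\tau=h(\Omega,\bar\zeta_0)/h(\Omega,\zeta_0)$. This function is meromorphic. By (1), $|\tau|\le1$, with strict inequality where $\phi>0$. So $\tau$ is a holomorphic map to the open disc.

Fix $x$ with $\phi(x)>0$. Replacing $\zeta_0$ by $\lambda\zeta_0+\mu\bar\zeta_0$ with $|\lambda|^2-|\mu|^2=1$ preserves $A$ and changes $\tau$ by an automorphism of the disc. We may thus assume that $\tau(x)=0$ and $h(\Omega_x,\zeta_0)=\sqrt{\phi(x)}$. Put
$$\zeta=\zeta_0/\sqrt{\phi(x)}=A\Omega_x/\phi(x)=\Omega_x+b+c.$$
Then $d\tau_x(X)=h(\theta X,\bar c)$, so (S) gives $\|c\|\le1$. The other formulas follow from (2).

We have shown that $|\nabla\log\phi|\le2\sqrt2$ on $\{\phi>0\}$. Hence $\phi$ cannot reach zero along a path of finite length, and $\phi>0$ everywhere. ∎

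By Proposition 1, the lemma applies to every $P_x$.

## 3. Proof of Theorem A

Part 1 is contained in Proposition 1.

**Part 2.** For $x\ne y$ we have $\beta(x,y)>1$, so the period map is injective. The continuous function $[\zeta]\mapsto h(P_o\zeta,\zeta)/h(\zeta,\zeta)$ on $\{h>0\}$ pulls back to the proper function $\beta(o,\cdot)$. So the period map is a closed embedding.

By (1),
$$|h(\Omega_x,\Omega_o)|^2\ge\beta(o,x)\ge\cosh^2d(o,x). \tag{4}$$
Thus the image lies in the affine chart $h(\cdot,\Omega_o)=1$. The function $\log|h(\Omega_x,\Omega_o)|^2$ is a Kähler potential and an exhaustion, so $N$ is Stein.

Apply Lemma 2 to $A=P_x$ at the point $o$. The vectors $\zeta,\bar\zeta$ span the complexified image of $P_x$, and $h(\zeta,\zeta)>0$. So the positive line $H_x^{3,0}$ is spanned by $\zeta+z\bar\zeta$ for some $|z|<1$. This vector lies in the affine chart and has norm at most $4$.

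**Part 3.** The vector $\rho(\gamma)\Omega_o$ is an $h$-unit vector in $H^{3,0}_{\gamma o}$. By (4), its norm at $o$ is at least $\cosh d(o,\gamma o)$. Since $\Gamma$ acts freely and properly on $N$, the representation is faithful and discrete.

**Part 4.** The real part map is a local diffeomorphism on $\hat N$. It maps $H_x^{3,0}$ bijectively onto $P_xV_{\mathbb R}$. Suppose $0\ne e\in P_xV_{\mathbb R}\cap P_yV_{\mathbb R}$. Then
$$e=P_xP_yP_xe=\beta(x,y)e,$$
so $x=y$. Hence the map is an open embedding.

It remains to show that it is proper on $S$. Let $e=\Omega_x+\bar\Omega_x$ and $Z(y)=h(e,\Omega_y)$, so that $|Z(x)|=1$. Apply Lemma 2 to $A=P_x$ at a point $y\ne x$. Then $e=Z\zeta+\bar Z\bar\zeta$, and in particular $Z\ne0$.

The unit vector $X$ in the direction of $\nabla\beta(x,\cdot)$ has $\theta X=-b/\|b\|$. Therefore
$$
\begin{aligned}
d\log|Z|(X)&=\operatorname{Re}h\big(b+(\bar Z/Z)\bar c,\ \theta X\big)\\
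&\ge\|b\|-\|c\|=\frac{1-1/\beta(x,y)}{\|b\|+\|c\|}\ge\tfrac13\tanh^2d(x,y).
\end{aligned}
$$
Integrating along the gradient line from $x$ to $o$ gives
$$\log\|e\|_o\ge\log|Z(o)|\ge\tfrac13\int_0^{d(o,x)}\tanh^2s\,ds\ge\tfrac13\big(d(o,x)-1\big).$$
Since $S\to N$ has compact fibres, $S\to V_{\mathbb R}$ is proper. ∎

## 4. An existence criterion

We use the following theorem of Simpson ([Si, Theorem 1 and §8]; see also [Si2]).

> Let $E=\bigoplus E^p$ be a holomorphic bundle on a compact Kähler surface. Let $\Theta:E^p\to E^{p-1}\otimes T^*$ be holomorphic, with $\Theta\wedge\Theta=0$. Suppose that $c_1(E)=0$ and $\mathrm{ch}_2(E)=0$. Suppose also that every graded $\Theta$-invariant subsheaf of intermediate rank has negative degree. Then there is a Hermitian metric, unique up to scale, for which the $E^p$ are orthogonal and $D=\nabla^{\rm Chern}+\Theta+\Theta^*$ is flat. This defines a complex variation of Hodge structure with irreducible monodromy.

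**Proposition 3.** *Let $M$ be a smooth projective surface with ample canonical class $K$. Let $L$ be a line bundle numerically equivalent to $\lambda K$, with $\lambda>1/3$. Let $C\in H^0(S^3T^*\otimes L^{-2})$ have three distinct linear factors at a general point. Suppose that*
$$3L^2-2L\cdot K+K^2=2c_2(M). \tag{5}$$
*Then $M$ has a PSK structure whose monodromy is Zariski dense in $\mathrm{Sp}(6,\mathbb R)$.*

*Proof.* Put
$$E=E^3\oplus E^2\oplus E^1\oplus E^0=L\oplus(L\otimes T)\oplus(L^{-1}\otimes T^*)\oplus L^{-1}.$$
For $s\in L$, $X,X'\in T$ and $\eta\in E^1$, define
$$\Theta_Xs=s\otimes X,\qquad \Theta_X(s\otimes X')=s\,C(X,X',\cdot),\qquad \Theta_X\eta=\eta(X).$$
The $\Theta_X$ commute because $C$ is symmetric. We have $c_1(E)=0$ and
$$\mathrm{ch}_2(E)=3L^2-2L\cdot K+K^2-2c_2(M)=0.$$

*Stability.* Measure degrees against $K$ and divide by $K^2$. The surface has a Kähler–Einstein metric (Aubin, Yau [Y]), so $T$ is semistable. Rank one subsheaves of $E^2$ and $E^1$ therefore have degree at most $\lambda-\frac12$ and $\frac12-\lambda$ respectively.

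At a general point, $C(X,\cdot,\cdot)\ne0$ for all $X\neq0$. This leaves only the following possibilities for an invariant graded subsheaf of intermediate rank.

| ranks in $E^3,E^2,E^1,E^0$ | degree at most |
|---|---|
| $(0,0,0,1)$, $(0,1,1,1)$, $(0,2,2,1)$ | $-\lambda$ |
| $(0,0,1,1)$, $(0,1,2,1)$ | $\frac12-2\lambda$ |
| $(0,0,2,1)$ | $1-3\lambda$ |

All these bounds are negative, so Simpson's theorem applies. Let $h$ be the resulting metric with its sign reversed on $E^2\oplus E^0$. It is $D$-flat.

*Real structure.* Define a holomorphic symplectic form $Q$ pairing $E^p$ with $E^{3-p}$ by
$$Q(s,t)=st\quad(t\in L^{-1}),\qquad Q(s\otimes X,\eta)=-s\,\eta(X).$$
Each $\Theta_X$ is skew for $Q$. Thus $Q$ identifies $(E,\Theta)$ with its dual. By uniqueness of the metric, we can rescale it so that this identification is an isometry. Then $Q$ is parallel for the Chern connection and $\Theta^*$ is skew for $Q$. So $Q$ is $D$-flat.

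Define a flat antilinear map $\kappa$ by $h(u,v)=iQ(u,\kappa v)$. Each fibre has a graded unitary basis $e_j\in E^3\oplus E^1$, $f_j\in E^0\oplus E^2$ with $Q(e_j,f_k)=\delta_{jk}$. In this basis,
$$\kappa e_j=-if_j,\qquad \kappa f_j=-ie_j.$$
Hence $\kappa^2=1$ and $Q$ is real with respect to $\kappa$.

The period map $x\mapsto E^3_x$ is holomorphic, with differential $\Theta:T\cong\operatorname{Hom}(E^3,E^2)$. The space $E^3\oplus E^2$ is Lagrangian, and $h$ has the required signs. This is a PSK structure.

*Zariski density.* The hypotheses pass to finite unramified covers. So we may assume that the complex Zariski closure $G$ of the monodromy is connected, and it still acts irreducibly. The connected irreducible subgroups of $\mathrm{Sp}(6,\mathbb C)$ are the whole group, $\mathrm{SL}_2$ acting on $S^5\mathbb C^2$, and the image of $\mathrm{SL}_2\times\mathrm{SL}_2$ acting on $\mathbb C^2\otimes S^2\mathbb C^2$.

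By the theorem of the fixed part, the Hodge components of a global flat tensor are flat, so they are annihilated by $\Theta$. A reductive group is the stabilizer of its invariant tensors. Thus the $\Theta_X$ at a point form a two-dimensional space of nilpotent elements of $\operatorname{Lie}G$.

This excludes $\mathfrak{sl}_2$. In $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, such a space is spanned by nilpotents $N_1,N_2$ of the two factors, and
$$(aN_1+bN_2)^3=3ab^2N_1N_2^2.$$
But $\Theta_X^3$ is multiplication by $C(X,X,X)$, which has no repeated factor at a general point. Hence $G=\mathrm{Sp}(6,\mathbb C)$. ∎

## 5. Proof of Theorem B

For the construction, let $\ell\ge8$ be divisible by $4$.

### The base surface

Let $Y$ be the blow-up of $\mathbb P^2$ at the three coordinate points. Its toric boundary $B$ is a hexagon of rational curves. The functions
$$x_1=z_2/z_3,\qquad x_2=z_3/z_1,\qquad x_3=z_1/z_2$$
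are morphisms $Y\to\mathbb P^1$. Along each component of $B$, exactly two of them have a zero or a pole.

Put $F_i=\{x_i=1\}$ and $F=F_1+F_2+F_3$. The three curves $F_i$ meet only at $y_0=(1:1:1)$. Each meets $B$ transversally in two points, and each component of $B$ contains one of these six points. We have $B\sim F\sim-K_Y$. This class is ample and $K_Y^2=6$.

### The cover

Set $z_3=1$ and consider two Galois extensions of $\mathbb C(Y)$.

The first is given by $a^\ell=z_1$ and $b^\ell=z_2$. It has group $(\mathbb Z/\ell)^2$ and is branched only along $B$.

The second is given by
$$z_1=1+(u^2+v^2)^2,\qquad z_2=1+(u^2-v^2)^2 .$$
It is the quotient of $\mathbb C^2$ by the group $G_0$ generated by
$$(u,v)\mapsto(-u,v),\quad (v,u),\quad (iu,iv).$$
This group has order $16$ and exponent $4$. We have $z_1-z_2=(2uv)^2$, and the Jacobian is a constant multiple of $uv(u^4-v^4)$. So over $Y\setminus B$ this cover is branched exactly along $F$, with index $2$. The point $y_0$ has a single preimage.

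The first cover is unramified at $y_0$, so the compositum has degree $16\ell^2$. Let $\pi:M_\ell\to Y$ be the normalization of $Y$ in the compositum.

This surface is smooth. Over $y_0$, the functions $(u,v)$ are local coordinates. Elsewhere $B+F$ has normal crossings, so the local cover is determined by the relations among the meridians in $(\mathbb Z/\ell)^2\times G_0$. These behave as follows.

* A meridian of $B$ has order $\ell$ in the first factor. Its $\ell$-th power is trivial in $G_0$, since $4\mid\ell$.
* At a corner of $B$, the two meridians form a basis of the first factor.
* A meridian of $F$ is trivial in the first factor and has order $2$ in the second.

Hence the local models of $\pi$ at the remaining ramification points are
$$(s,t)\mapsto(s^\ell,t),\quad(s,t^2),\quad(s^\ell,t^\ell),\quad(s^\ell,t^2). \tag{6}$$

### Chern numbers

Write $\pi^*B=\ell\tilde B$, $\pi^*F=2\tilde F$ and $H=\pi^*(-K_Y)$. Then $H^2=96\ell^2$. The ramification formula gives
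$$K\equiv\pi^*\Big(K_Y+(1-\tfrac1\ell)B+\tfrac12F\Big)\equiv\big(\tfrac12-\tfrac1\ell\big)H .$$
So $K$ is ample, $M_\ell$ is the minimal model in the statement, and $K^2=24(\ell-2)^2$.

To compute $c_2$, stratify $Y$ as follows.

| stratum | Euler number | order of stabilizer |
|---|---|---|
| $Y\setminus(B\cup F)$ | $2$ | $1$ |
| open parts of $F$ | $-3$ | $2$ |
| open parts of $B$ | $-6$ | $\ell$ |
| corners of $B$ | $6$ | $\ell^2$ |
| $B\cap F$ | $6$ | $2\ell$ |
| $y_0$ | $1$ | $16$ |

Thus
$$c_2=16\ell^2\Big(2-\frac32-\frac6\ell+\frac6{\ell^2}+\frac3\ell+\frac1{16}\Big)=9\ell^2-48\ell+96 .$$

### The cubic form

The form $\pi^*(dx_i/x_i)$ has simple poles along the components of $\tilde B$ on which $x_i$ is $0$ or $\infty$, and no other poles. It vanishes along the preimage of $F_i$. So the symmetric product
$$C=\pi^*\Big(\frac{dx_1}{x_1}\cdot\frac{dx_2}{x_2}\cdot\frac{dx_3}{x_3}\Big)$$
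is a holomorphic section of $S^3T^*\otimes\mathcal O(2\tilde B-\tilde F)$. Its three factors are distinct at a general point.

The function $f=2uv(u^4-v^4)$ satisfies
$$f^2=(z_1-z_2)(z_1-1)(z_2-1).$$
So $\operatorname{div}f=\tilde F+\frac\ell2B'$ for an integral divisor $B'$ supported on $\tilde B$. Put $L=\mathcal O(-\frac\ell4B'-\tilde B)$. Then
$$L^{\otimes2}\cong\mathcal O(\tilde F-2\tilde B),\qquad L\equiv\big(\tfrac14-\tfrac1\ell\big)H\equiv\frac{\ell-4}{2\ell-4}K .$$
The last coefficient exceeds $1/3$ exactly when $\ell>8$. Finally,
$$
\begin{aligned}
3L^2-2L\cdot K+K^2&=18(\ell-4)^2-24(\ell-2)(\ell-4)+24(\ell-2)^2\\
&=18\ell^2-96\ell+192=2c_2 .
\end{aligned}
$$
For $\ell\ge12$, Proposition 3 gives a PSK structure with Zariski dense monodromy.

### The remaining assertions

The signature $\sigma$ and Euler number $\chi$ of $M_\ell$ satisfy
$$3\sigma=c_1^2-2c_2=6(\ell^2-16)>0,\qquad \chi-3\sigma=3c_2-c_1^2=3(\ell-8)^2>0.$$
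An oriented closed locally symmetric $4$-manifold has $\sigma=0$ or $\chi=3|\sigma|$. So no finite cover of $M_\ell$ is homotopy equivalent to one. The ratio
$$\frac{3c_2-c_1^2}{c_1^2}=\frac18\Big(\frac{\ell-8}{\ell-2}\Big)^2$$
is determined by $|\sigma|/\chi$ and is strictly increasing in $\ell$. This distinguishes the surfaces up to finite covers and homotopy equivalence.

Affine automorphisms of $S$ fix its centre, so they form a closed subgroup of $\mathrm{GL}(6,\mathbb R)$. This subgroup contains $\rho(\Gamma)$, which acts cocompactly on $S$. By Zariski density, its Lie algebra is an $\mathrm{Sp}$-invariant subalgebra of
$$\mathfrak{gl}_6=\mathbb R\oplus\mathfrak{sp}_6\oplus\Lambda^2_0.$$
A nonzero such subalgebra contains $\mathbb R$ or $\mathfrak{sp}_6$. Neither is tangent to $S$, because $S$ is transverse to the radial direction. So the group is discrete. ∎

## 6. Proof of Theorem C

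Let $s_1\ge s_2\ge\cdots$ denote singular values. By [GGKW, Theorem 1.3], it suffices to prove two things.

* The ratio $(s_2/s_3)(\rho(\gamma))$ tends to infinity as $\gamma\to\infty$.
* There is a continuous equivariant map from $\partial\Gamma$ to the isotropic planes that is transverse and dynamics-preserving.

Here *transverse* means that $Q$ pairs the planes of distinct boundary points nondegenerately. *Dynamics-preserving* means that attracting fixed points go to attracting fixed points.

The space $N$ is Gromov hyperbolic, with boundary $\partial\Gamma$. The group $\Gamma$ acts on $\mathcal A$ by conjugation, and $\gamma P_x=P_{\gamma x}$. The $P_x$ span $\mathcal A$. Indeed, their span is $\mathrm{Sp}$-invariant by Zariski density, and $P_x$ has nonzero components in both irreducible summands of $\mathcal A=\mathbb R\oplus\Lambda_0^2$.

For $\eta\in\partial\Gamma$, let $\Lambda_\eta$ be the set of nonzero limits of sequences $t_jP_{x_j}$ with $t_j>0$ and $x_j\to\eta$. By Lemma 2,
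$$\beta(o,x)\le\|P_x\|_o\le8\beta(o,x).$$
Hence $t_j\to0$, and each $\xi\in\Lambda_\eta$ has rank two and satisfies $\xi^2=0$, $\phi_\xi\ge0$ and $\phi_\xi(o)>0$. So Lemma 2 applies to $\xi$, and the image of $\xi$ is an isotropic plane.

The sets $\Lambda_\eta$ are nonempty and $\gamma\Lambda_\eta=\Lambda_{\gamma\eta}$. The set of pairs $(\eta,\xi)$ with $\xi\in\Lambda_\eta$ and $\phi_\xi(o)=1$ is compact.

**Step 1: growth.** *For every $R$ there is a constant $k_R$ such that, if $\xi\in\Lambda_\eta$ and $p$ is within distance $R$ of a geodesic ray from $y$ to $\eta$, then*
$$\log\phi_\xi(y)\ge\log\phi_\xi(p)+2d(y,p)-k_R. \tag{7}$$

Parametrize the downward gradient line of $\beta(x_j,\cdot)$ from $y$ to $x_j$ by arc length. Since $0\le 2r-\log\beta\le\log4$, Proposition 1 shows that $\log\beta$ drops by at least $2s-\log4$ on any segment of length $s$. As $\log\beta$ is $3$-Lipschitz, the line is a quasi-geodesic with uniform constants.

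By the Morse lemma, for large $j$ the line passes within a distance of $p$ bounded in terms of $R$. This proves (7) for $\beta(x_j,\cdot)$. Now pass to the limit.

**Step 2: transversality.** *If $\xi\in\Lambda_\eta$, $\xi'\in\Lambda_{\eta'}$ and $\eta\ne\eta'$, then $\langle\xi,\xi'\rangle>0$.*

Fix a point on a geodesic from $\eta$ to $\eta'$. For every $y$, this point is uniformly close to one of the rays $[y,\eta)$ and $[y,\eta')$. By (7), $\phi_\xi+\phi_{\xi'}$ is proper. Let $x$ be a minimum point.

Let $\zeta=\Omega+b+c$ and $\zeta'=\Omega+b'+c'$ be the vectors given by Lemma 2 at $x$. Put $s=\|c\|$ and $s'=\|c'\|$, both at most $1$. The gradients of $\phi_\xi$ and $\phi_{\xi'}$ are opposite at $x$. So there is a unit vector $e\in H^{2,1}$ with
$$b=qe,\qquad b'=-q'e,\qquad q=\sqrt{1+s^2},\qquad q'=\sqrt{1+s'^2}.$$
Then
$$h(\zeta,\zeta')=1+qq'+h(c,c'),\qquad h(\zeta,\bar\zeta')=iQ(e,\,qc'+q'c).$$
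Put $m=\operatorname{Re}h(c,c')$. By (1),
$$
\begin{aligned}
\frac{\langle\xi,\xi'\rangle}{\phi_\xi(x)\phi_{\xi'}(x)}
&\ge(1+qq'+m)^2-(q^2s'^2+q'^2s^2+2qq'm)\\
&=(1+m)^2+2qq'+1-s^2s'^2>0 .
\end{aligned}
$$
Up to a nonzero factor, $\langle\xi,\xi'\rangle$ is the determinant of the pairing $Q$ between the two image planes. So these planes are transverse.

**Step 3: limits have rank one.** Suppose that $\gamma_jo\to\eta$ and $\gamma_j^{-1}o\to\eta^-$. Put
$$T_j=\gamma_j/\beta(o,\gamma_jo)\in\operatorname{End}\mathcal A.$$
The Lipschitz bound gives
$$0<\langle T_jP_y,P_x\rangle\le e^{3d(o,y)}\langle T_jP_o,P_x\rangle\le e^{3d(o,y)+3d(o,x)}. \tag{8}$$
The $P_x$ span $\mathcal A$, so the $T_j$ are bounded. Let $T$ be a subsequential limit and put $\xi=TP_o\in\Lambda_\eta$.

Every $A\in\operatorname{im}T$ has two properties. First, $\phi_A/\phi_\xi$ is bounded, by (8). Second, $A^2=0$, because
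$$(T_jA_0)^2=T_j(A_0^2)/\beta(o,\gamma_jo)\to0\qquad\text{for all }A_0\in\mathcal A.$$

Suppose that $T$ has rank at least two. Take singular value decompositions of $\rho(\gamma_j)$. Pass to a subsequence along which the orthogonal factors converge and all ratios $s_a/s_b$ converge in $[0,\infty]$. In a suitable basis, $\operatorname{im}T$ is spanned by the $e_a\wedge e_b$ with $\lim s_as_b/(s_1s_2)>0$.

Let $W$ be spanned by the $e_b$ with $\lim s_b/s_2>0$. Then $\operatorname{im}T=e_1\wedge W$ if $s_2/s_1\to0$, and $\operatorname{im}T=\Lambda^2W$ otherwise. In either case $\dim W\ge3$. So we can write $\xi=e\wedge f$ and find $\xi_1=e\wedge f_1\in\operatorname{im}T$ not proportional to $\xi$.

Subtract a multiple of $\xi$ from $\xi_1$ so that $\inf\phi_{\xi_1}/\phi_\xi=0$. The element $\xi_1$ still has rank two, and $\phi_{\xi_1}\not\equiv0$ because the $P_x$ span. By Lemma 2, the functions
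$$u=\log\phi_\xi,\qquad w=\log(\phi_{\xi_1}/\phi_\xi)$$
are smooth and Lipschitz. By construction, $w$ is unbounded.

For $x\in N$ and $t\in\mathbb R$, apply (3) to
$$A=(1-t)\frac{\xi}{\phi_\xi(x)}+t\frac{\xi_1}{\phi_{\xi_1}(x)}.$$
This gives $|\nabla u+t\nabla w|\ge2$ at $x$, for every $t$. So at every point there is a unit vector $X$ with $du(X)\le-2$ and $dw(X)=0$.

For each $\varepsilon>0$, a partition of unity then gives a smooth vector field with
$$|X|\le1,\qquad du(X)\le-1,\qquad |dw(X)|\le\varepsilon.$$
Let $\varepsilon\to0$ and apply Arzelà–Ascoli to the orbits. From every point $y$ we obtain a $1$-Lipschitz ray on which $w$ is constant and $u$ decreases at rate at least $1$.

Since $u$ is $3$-Lipschitz, these rays are uniform quasi-geodesics. They all end at $\eta$, because by (7), $u\to+\infty$ along a quasi-geodesic ray with any other endpoint. Any two of them therefore come within a uniform distance of each other. As $w$ is Lipschitz and constant on each ray, $w$ is bounded. This is a contradiction.

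So every limit $T$ has rank one. The two largest singular values of $\Lambda^2\rho(\gamma)$ are $s_1s_2$ and $s_1s_3$, so $s_2/s_3\to\infty$. Since $\langle\xi,P_o\rangle=1$, we also get
$$TA=\langle\xi^-,A\rangle\,\xi,\qquad \xi^-=\lim\frac{P_{\gamma_j^{-1}o}}{\beta(o,\gamma_jo)}\in\Lambda_{\eta^-}. \tag{9}$$

**Step 4: the boundary map.** Given $\eta$, choose $\gamma_jo\to\eta$ within bounded distance of a geodesic ray. After passing to a subsequence, (9) holds and $\gamma_j^{-1}\eta\to\eta^+\ne\eta^-$.

Let $\xi'\in\Lambda_\eta$. Along a further subsequence, positive multiples of $\gamma_j^{-1}\xi'$ converge to some $\xi^+\in\Lambda_{\eta^+}$. Applying $T_j$, we see that positive multiples of $\xi'$ converge to $\langle\xi^-,\xi^+\rangle\xi$. This is nonzero by Step 2. Hence $\Lambda_\eta=\mathbb R_{>0}\,\xi$.

The map $\eta\mapsto\operatorname{im}\xi$ is therefore well defined and equivariant. It is continuous because its graph is compact, and it is transverse by Step 2.

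Finally, let $\gamma$ have infinite order and apply (9) to its powers. The normalized powers converge to a rank one operator of nonzero trace $\langle\xi^-,\xi\rangle$. So $\gamma$ has a simple dominant eigenvalue on $\mathcal A$, with eigenline $\mathbb R\xi$. The boundary map is thus dynamics-preserving. ∎

## 7. Proof of Corollary D

The first sentence follows from Theorems A and B. By Theorem C, it remains to prove hyperbolicity and the curvature assertion.

**The case $8\mid\ell$.** By §5, the surface $M_8$ has ample canonical class and $c_1^2=3c_2$. So it is a ball quotient [Y].

Each component of $\tilde B\subset M_8$ is fixed pointwise by a nontrivial deck transformation, so it is totally geodesic. Where two components cross, their tangent lines are distinct eigenlines of an isometry, so they are orthogonal. By (6), the map $M_\ell\to M_8$ is branched exactly over $\tilde B$, with local models $(s^d,t)$ and $(s^d,t^d)$, where $d=\ell/8$.

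By Allcock's extension of a theorem of Gromov [Al, §4], a branched cover of this form over mutually orthogonal, totally geodesic submanifolds of codimension two inherits a negative upper curvature bound from the base. So $M_\ell$ has a locally CAT$(-1)$ metric, and its fundamental group is hyperbolic.

**The case $\ell=12$.** The weights $\mu=(3,3,3,7,8)/12$ satisfy the Deligne–Mostow integrality condition, and no subset of them has sum $1$. The space of $\mu$-stable configurations of five points on $\mathbb P^1$ is $Y$: put the last two points at $0,\infty$ and the first three at $z_1,z_2,z_3$.

By [DM], $Y$ is the quotient of the ball by a cocompact lattice, with ramification indices $(1-\mu_i-\mu_j)^{-1}$. These indices are $2$ along $F$, and alternately $6$ and $12$ along the components of $B$. Let $Z\to Y$ be the smooth ball quotient given by a torsion-free normal subgroup of finite index.

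Let $M'$ be a component of the normalization of $M_{12}\times_YZ$. The map $M'\to M_{12}$ is unramified in codimension one, so it is unramified by purity of the branch locus. The Galois cover $M'\to Z$ is branched with index $2$, exactly over the preimage of the three disjoint components of index $6$. This preimage is a smooth totally geodesic divisor.

By Zheng's extension of the Mostow–Siu construction [Z, Theorem 1], a smooth Galois cover of a compact ball quotient branched along such a divisor has a Kähler metric of negative sectional curvature. So $M'$ has such a metric, and $\pi_1(M_{12})$ is hyperbolic. ∎
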